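\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Rad}{\mathcal{R}}
\newcommand{\HH}{\mathfrak{H}}
\newcommand{\ba}{\boldsymbol{\alpha}}
\newcommand{\bs}{\boldsymbol{\sigma}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\title[Lieb-Thirring inequalities for Dirac electrons]{Lieb-Thirring inequalities for Dirac electrons and stability of matter up to the critical charge}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a Hardy-Lieb-Thirring inequality for the magnetic Dirac operator on its positive spectral subspace, with any number of Coulomb singularities of the critical strength $\kappa_c=2/(\pi/2+2/\pi)$. It implies that, for a small fine structure constant $\alpha$, no-pair matter with a self-generated magnetic field is stable if and only if $Z\alpha\leq\kappa_c$. For $\alpha=1/137$ we obtain stability for $Z\leq124$ without the field, which is optimal, and for $Z\leq112$ with the field.
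\end{abstract}

\maketitle

\section{Introduction}

A Lieb-Thirring inequality may survive the subtraction of a critical Hardy weight from the kinetic energy. On the half-line, Ekholm and Frank \cite{EkFr2} proved that
\begin{equation}\label{eq:ef}
\tr\left(-\frac{d^2}{dr^2}-\frac1{4r^2}-V\right)_-^\gamma\leq C_\gamma\int_{\R_+}V_+^{\gamma+\frac12}\,dr
\end{equation}
for all $\gamma\geq1/2$, where $v_\pm:=\max\{\pm v,0\}$. Such bounds hold also for the Laplacian \cite{EkFr1} and its fractional powers \cite{FrLiSe1}. Their main application is to the stability of relativistic matter, where the Coulomb potential is itself a Hardy weight. Put $p=-i\nabla$. For the kinetic energy $|p|$, Lieb and Yau \cite{LiYa} proved stability up to the critical value $Z\alpha=2/\pi$, where $Z$ is the nuclear charge and the fine structure constant $\alpha$ is small enough. Frank, Lieb and Seiringer \cite{FrLiSe1,FrLiSe2} extended this to $|p+A|$.

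Electrons, however, are described by the Dirac operator
\[
D_A=\ba\cdot(p+A)+m\beta\qquad\text{in } L_2(\R^3,\C^4).
\]
In the no-pair model, which goes back to Brown and Ravenhall, they are confined to its positive spectral subspace $\HH_A$. This raises the critical coupling. Evans, Perry and Siedentop \cite{EvPeSi} showed that $D_0-\kappa/|x|$ is bounded from below on $\HH_0$ if and only if
\[
\kappa\leq\kappa_c:=\frac{2}{\pi/2+2/\pi}=0.90603\ldots
\]
For $\kappa=Z\alpha$ and $\alpha=1/137$ this means $Z\leq124$.

To our knowledge it has remained open whether no-pair \emph{matter} is stable up to this threshold, even for small $\alpha$ and $A=0$. Lieb, Siedentop and Solovej \cite{LiSiSo} proved stability with a self-generated magnetic field for $Z\leq56$. They compare $D_A$ with $|p+A|$, a method which cannot pass $Z\alpha=2/\pi$. Without the field, Hoever and Siedentop \cite{HoSi} reached $Z\leq88$. The value $\kappa_c$ has been reached for one electron and many nuclei without a field \cite{BaEv}, and for one electron and one nucleus in a field \cite{MaSt}.

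We settle this question by means of the inequality
\begin{equation}\label{eq:intro}
\tr_{\HH_A}\left(D_A-\frac{\kappa_c}{\delta}-V\right)_-\leq C\left(\sum_j\frac1{d_j}+\int_{\R^3}\big(V_+^4+|B|^2\big)\,dx\right),
\end{equation}
which is Theorem \ref{main} below. Here $\delta$ is the distance to a finite set of nuclei, $2d_j$ is the distance from the $j$-th nucleus to its nearest neighbor, and $B=\nabla\times A$. For one nucleus, $A=0$ and $m=0$, this is due to Frank \cite{Fr}. For related bounds on powers of the Pauli operator see \cite{BlFo}.

The obstacle in proving \eqref{eq:intro} is that multiplication by a cut-off function leads out of $\HH_A$, and outside of $\HH_A$ the coupling $\kappa_c$ is supercritical. We therefore pass from $\psi\in\HH_A$ to the function $e^{-tD_A}\psi$ on a four-dimensional half-space. There the constraint becomes the \emph{local} equation $(\partial_t+D_A)\Psi=0$. Our main ingredient is a Hardy inequality with constant $\kappa_c$ which holds for all functions on the half-space and contains this equation through an explicit Lagrange multiplier. Its remainder is the form of the half-line operator in \eqref{eq:ef}, and this remainder controls the field, the potential and the mass near each nucleus.

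Several other ideas are borrowed. The size of the localization regions is chosen by an integral condition, as in \cite{We,EkFr2}. The use of the Birman-Koplienko-Solomyak inequality and of the symmetry of the Dirac spectrum is from \cite{LiSiSo}. Our explicit bound with a magnetic field uses a refined Kato inequality of the type introduced by Stein and Weiss \cite{StWe}.

\section{Main results}

Throughout, $m\geq0$, and $A\in L_6(\R^3,\R^3)$ satisfies $\nabla\cdot A=0$ and $B\in L_2$. Every field of finite energy has such a vector potential, and $\|\nabla A\|_2=\|B\|_2$, see \cite{LiSe}. The operator $D_A$ is self-adjoint on $H^1$, and $\HH_A$ is its spectral subspace for $(0,\infty)$. By an \emph{electron system} we mean a finite orthonormal family $(\psi_n)$ in $\HH_A\cap H^{1/2}$. Expectation values are understood as quadratic forms.

Let $R_1,\ldots,R_M\in\R^3$ be distinct and put
\[
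\delta(x):=\min_j|x-R_j|,\qquad d_j:=\tfrac12\min_{i\neq j}|R_i-R_j|.
\]
If $M=1$, then $d_1$ denotes an arbitrary positive number. The \emph{cell} of $R_j$ is the set where $\delta(x)=|x-R_j|$. The precise form of \eqref{eq:intro} is

\begin{theorem}\label{main}
There is a universal constant $C$ such that for all $m$, $A$, $R_j$ as above, all $0\leq V\in L_4(\R^3)$ and all electron systems,
\[
\sum_n\left(\psi_n,\left(D_A-\frac{\kappa_c}\delta-V\right)\psi_n\right)\geq-C\left(\sum_j\frac1{d_j}+\int_{\R^3}\big(V^4+|B|^2\big)\,dx\right).
\]
\end{theorem}

For the physical value of $\alpha$ we need explicit constants. In the cell of $R_j$ we write $r=|x-R_j|$ and define
\[
W_\kappa(x):=\frac\kappa r+\begin{cases}0.02/d_j,& r\leq0.9\,d_j,\\ f_\kappa/r,& r>0.9\,d_j,\end{cases}
\qquad f_\kappa:=\sqrt{\frac{2\kappa}{137}}+\frac1{274}.
\]

\begin{theorem}\label{explicit}
Let $(\psi_n)$ be an electron system. If $A=0$, then
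\begin{equation}\label{eq:expla}
\sum_n\big(\psi_n,(D_0+12m-W_{\kappa_c})\psi_n\big)\geq-12.3\sum_j\frac1{d_j}.
\end{equation}
For arbitrary $A$ and $\kappa=112/137$,
\begin{equation}\label{eq:explb}
\sum_n\big(\psi_n,(D_A+46m-W_\kappa)\psi_n\big)\geq-11\sum_j\frac1{d_j}-\frac{133}{8\pi}\int_{\R^3}|B|^2\,dx.
\end{equation}
\end{theorem}

The no-pair Hamiltonian of $N$ electrons and $M$ nuclei with charges $0\leq Z_j\leq Z$ is the quadratic form
\begin{gather*}
H:=\sum_{i=1}^ND_{A,i}+\alpha V_c+\frac1{8\pi\alpha}\int_{\R^3}|B|^2\,dx,\\
V_c:=\sum_{i<k}\frac1{|x_i-x_k|}-\sum_{i,j}\frac{Z_j}{|x_i-R_j|}+\sum_{j<l}\frac{Z_jZ_l}{|R_j-R_l|},
\end{gather*}
on the $H^{1/2}$-functions in $\bigwedge^N\HH_A$.

\begin{theorem}\label{stability}
The following bounds hold for all $N$, $M$, $R_j$ and $m\geq0$.
\begin{enumerate}
\item[(i)] There is a universal $\alpha_0>0$ such that $H\geq0$ for all $A$ whenever $\alpha\leq\alpha_0$ and $Z\alpha\leq\kappa_c$.
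\item[(ii)] If $A=0$, $\alpha\leq1/137$ and $Z\alpha\leq\kappa_c$, then $H\geq-12mN$.
\item[(iii)] If $\alpha\leq1/137$ and $Z\alpha\leq112/137$, then $H\geq-46mN$ for all $A$.
\end{enumerate}
\end{theorem}

\begin{remark}
The condition $Z\alpha\leq\kappa_c$ is necessary already for $N=M=1$ and $A=0$, by \cite{EvPeSi}. In particular, for $\alpha=1/137$ and integer charges, Brown-Ravenhall matter is stable if and only if $Z\leq124$.
\end{remark}

\begin{remark}
A zero mode of the Pauli operator \cite{LoYa} gives an eigenfunction of $D_A$ with eigenvalue $m$. Scaling it shows that the field term in Theorem \ref{main} cannot be dropped, and that some upper bound on $\alpha$ is needed in (i).
\end{remark}

\begin{remark}
We do not show that $\alpha_0\geq1/137$. For the physical value of $\alpha$ \emph{with} a self-generated field, the charges $113\leq Z\leq124$ remain open.
\end{remark}

\section{Proof of the Lieb-Thirring inequalities}

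We state the ingredients in Subsections \ref{sec:half} and \ref{sec:pauli}, and then prove Theorems \ref{main} and \ref{explicit}. The letter $C$ denotes universal constants.

\subsection{Forms on a half-space}\label{sec:half}

On $\R^4_+=\{(x,t):x\in\R^3,\ t>0\}$ we put $\rho:=(|x|^2+t^2)^{1/2}$. We write $\iint$ for integrals over $\R^4_+$, $\int\ldots dx$ for integrals over its boundary, and $\nabla$ for the gradient in all four variables. Let
\[
\D:=\partial_t+\ba\cdot p,\qquad\Gamma:=\frac{t+i\ba\cdot x}\rho,\qquad\mu:=\frac{\pi^2-4}{\pi^2+4}\in(0.423,0.424).
\]
The matrix $\Gamma$ is unitary. For $\Phi\in H^1(\R^4_+,\C^4)$ we define
\begin{align*}
\G[\Phi]&:=\iint\left(|\nabla\Phi|^2-\frac{2\mu}\rho\re\langle\Phi,\Gamma\D\Phi\rangle\right)-\kappa_c\int\frac{|\Phi|^2}{|x|}\,dx,\\
\Rad[\Phi]&:=\iint\rho^{-2}|\partial_\rho(\rho\Phi)|^2,
\end{align*}
and for scalar functions
\[
\G_0[\Phi]:=\iint|\nabla\Phi|^2-\frac2\pi\int\frac{|\Phi|^2}{|x|}\,dx .
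\]
By the inequalities of Hardy and Kato these forms are continuous on $H^1$.

\begin{proposition}\label{key}
For every measurable $h:\R_+\to[0,1]$ and every $\Phi\in H^1$,
\begin{gather}
\G[\Phi]\geq\Rad[\Phi]+\int h(|x|)\frac{|\Phi|^2}{|x|}\,dx-4\iint h(\rho)\frac{|\Phi|^2}{\rho^2},\label{eq:key1}\\
\iint h(\rho)|\nabla\Phi|^2\leq C\left(\G[\Phi]+\iint h(\rho)\frac{|\Phi|^2}{\rho^2}\right).\label{eq:key2}
\end{gather}
In particular, $\G\geq\Rad$. Inequality \eqref{eq:key1} also holds with $\G_0$ in place of $\G$.
\end{proposition}

We defer the proof to Section \ref{sec:interval}.

On each ray from the origin, $\Rad[\Phi]$ equals $\int_0^\infty|v'|^2\rho\,d\rho$ with $v=\rho\Phi$. This is the ground-state representation of the operator $-\frac{d^2}{d\rho^2}-\frac1{4\rho^2}$. The identity $\int|v|^2d\rho=-2\re\int\langle v,v'\rangle\rho\,d\rho$ gives, for every $\eta>0$,
\begin{equation}\label{eq:mass}
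2\mu m\iint\frac{|\Phi|^2}\rho\leq\eta\Rad[\Phi]+\frac{4\mu^2}\eta m^2\iint|\Phi|^2.
\end{equation}
The lowest Dirichlet eigenvalue of the unit disc exceeds $5.78$. In the variable $\rho^{\sigma/2}$ this says that, if $\Phi$ vanishes for $\rho\geq1$,
\begin{equation}\label{eq:bessel}
\Rad[\Phi]\geq5.78\,\frac{\sigma^2}4\iint\rho^{\sigma-2}|\Phi|^2,\qquad\sigma>0.
\end{equation}

\begin{corollary}
Assume that $\Phi$ vanishes for $\rho\geq1$. Then for every $\sigma>0$,
\begin{equation}\label{eq:soft}
\iint\rho^\sigma\left(|\nabla\Phi|^2+\frac{|\Phi|^2}{\rho^2}\right)+\int|x|^{\sigma-1}|\Phi|^2\,dx\leq C_\sigma\G[\Phi].
\end{equation}
Moreover,
\begin{equation}\label{eq:hard}
\G[\Phi]\geq0.03\,\Rad[\Phi]+4\iint|\Phi|^2+0.1\int|\Phi|^2\,dx,
\end{equation}
and \eqref{eq:hard} also holds with $\G_0$ in place of $\G$.
\end{corollary}

\begin{proof}
For \eqref{eq:soft}, use $h=\rho^\sigma$ on $(0,1)$ together with \eqref{eq:bessel} and $\Rad\leq\G$. For \eqref{eq:hard}, use $h=0.1\rho$ on $(0,1)$ and note that by \eqref{eq:bessel}
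\[
\iint\left(4+\frac{0.4}\rho\right)|\Phi|^2\leq\frac{5.6}{5.78}\Rad[\Phi]\leq0.97\,\Rad[\Phi].\qedhere
\]
\end{proof}

\subsection{The exclusion principle}\label{sec:pauli}

We use three known bounds. For Hermitian matrix-valued $w$ on $\R^3$,
\begin{align}
\tr\big((p+A)^2-w\big)_-^{1/2}&\leq\frac1{16\pi}\int\tr w_+^2\,dx,\label{eq:lt12}\\
\tr\big((p+A)^2-w\big)_-&\leq\frac{1.456}{15\pi^2}\int\tr w_+^{5/2}\,dx.\label{eq:lt1}
\end{align}
These come from the operator-valued one-dimensional bounds of \cite{HuLaWe} and \cite{FrHuJeNa} by the induction in the dimension of \cite{LaWe}, which allows for a magnetic field. (The factor $1.456$ was recently lowered in \cite{ReSc}, but we do not need this.) The third is the Birman-Koplienko-Solomyak inequality for non-negative operators, see \cite{LiSiSo},
\begin{equation}\label{eq:bks}
\tr(X_1-X_2)_-\leq\tr(X_1^2-X_2^2)_-^{1/2}.
\end{equation}

Recall that $D_A^2=(p+A)^2+\Sigma\cdot B+m^2$, where the matrix $\Sigma\cdot B$ has the double eigenvalues $\pm|B|$. The unitary matrix $J=\ba_1\ba_2\ba_3\beta$ anticommutes with $D_A$ and commutes with $\Sigma$. Hence, for an electron system, the functions $\psi_n$ and $J\psi_n$ together are orthonormal. If a contraction $T$ and a semibounded operator $X$ commute with $J$, the variational principle therefore gives
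\begin{equation}\label{eq:half}
\sum_n(T\psi_n,XT\psi_n)\geq-\tfrac12\tr X_-.
\end{equation}

\subsection{Proof of Theorem \ref{main}}\label{sec:proof}

\emph{Step 1. Localization.} For $\psi\in\HH_A\cap H^{1/2}$ let $\Psi(\cdot,t):=e^{-t|D_A|}\psi$. This function lies in $H^1(\R^3\times(0,t_0))$ for every $t_0$. By the spectral theorem,
\[
(\partial_t+D_A)\Psi=0,\qquad(\psi,D_A\psi)=\E[\Psi]:=\iint\big(|\partial_t\Psi|^2+|D_A\Psi|^2\big).
\]
Let $\rho_j$ be the distance to $(R_j,0)$. Given $0<\nu\leq2$ and $0<\ell_j\leq d_j$, put
\[
\chi_j:=\big(1-(\rho_j/\ell_j)^\nu\big)_+,\qquad\chi_0:=\Big(1-\sum_{j\geq1}\chi_j^2\Big)^{1/2}.
\]
The half-balls $\{\rho_j<\ell_j\}$ are disjoint. By Hardy's inequality, multiplication by these functions preserves $H^1$. Since $\sum_{j\geq0}\chi_j\nabla\chi_j=0$, expanding the squares gives
\begin{equation}\label{eq:ims}
(\psi,D_A\psi)-\kappa_c\int\frac{1-\chi_0^2}\delta|\psi|^2\,dx=\E[\chi_0\Psi]+\sum_{j\geq1}I_j,
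\end{equation}
where
\[
I_j:=\E[\chi_j\Psi]-\iint\frac{|\nabla\chi_j|^2}{1-\chi_j^2}|\Psi|^2-\kappa_c\int\frac{|\chi_j\psi|^2}{|x-R_j|}\,dx .
\]

To estimate $I_j$ we translate and scale so that $R_j=0$ and $\ell_j=1$. We write $\chi=\chi_j$ and $\Phi=\chi\Psi$. Since $\D\chi=\chi'(\rho)\Gamma^*$, the equation for $\Psi$ yields
\[
\Gamma\D\Phi=\chi'\Psi-\Gamma(\ba\cdot A+m\beta)\Phi .
\]
Furthermore,
\[
\E[\Phi]\geq\iint\big(|\nabla\Phi|^2-2\sqrt3\,|A||\Phi||\nabla\Phi|+m^2|\Phi|^2\big).
\]
Inserting the definition of $\G$ and using \eqref{eq:mass}, we obtain
\begin{equation}\label{eq:inner}
\begin{split}
I_j\geq{}&\G[\Phi]-\eta\Rad[\Phi]-\Big(\frac{4\mu^2}\eta-1\Big)m^2\iint|\Phi|^2\\
&-\iint_{\rho<1}e\,|\Psi|^2-4\iint|A||\Phi|\Big(|\nabla\Phi|+\frac{|\Phi|}\rho\Big)
\end{split}
\end{equation}
with
\begin{equation}\label{eq:e}
e:=\frac{\chi'^2}{1-\chi^2}-\frac{2\mu\chi\chi'}\rho=\rho^{\nu-2}\Big(\frac{\nu^2}{1+\chi}+2\mu\nu\chi\Big).
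\end{equation}

\emph{Step 2. The radii.} We now take $\nu=1/32$ and $\eta=3/4>4\mu^2$. Then the first line on the right side of \eqref{eq:inner} is at least $\frac14\G[\Phi]$. Let $\epsilon>0$ be a small constant, to be fixed in Step 3, and let $\ell_j$ be the largest $\ell\leq d_j$ with
\[
\ell\int_{|x-R_j|<\ell}\big(|\nabla A|^2+V^4\big)\,dx\leq\epsilon .
\]
Either $\ell_j=d_j$ or equality holds here. Since the balls are disjoint,
\begin{equation}\label{eq:radii}
\sum_j\frac1{\ell_j}\leq\sum_j\frac1{d_j}+\frac1\epsilon\int\big(|B|^2+V^4\big)\,dx .
\end{equation}

\emph{Step 3. Near a nucleus.} We return to the scaled variables. Let $\bar A$ be the mean of $A$ over the unit ball. Replacing $A$ by $A-\bar A$ and $\Psi$ by $e^{i\bar A\cdot x}\Psi$ changes neither $I_j$ nor the equation for $\Psi$. By the Poincar\'e-Sobolev inequality we may thus assume that $\|A\|_6\leq C\epsilon^{1/2}$ on the unit ball. We also have $\|V\|_4\leq\epsilon^{1/4}$ there.

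The Sobolev and trace inequalities, applied to $\rho^{1/10}\Phi$, and \eqref{eq:soft} show that
\[
\|\rho^{1/10}\Phi\|_{L_4(\R^4_+)}^2+\big\||x|^{1/10}\Phi(\cdot,0)\big\|_{L_3(\R^3)}^2\leq C\G[\Phi].
\]
The function $\rho^{-1/5}$ is locally in $L_{12}$, both on $\R^4_+$ and on $\R^3$. We apply H\"older's inequality with the exponents $(6,12,4,2)$ in the half-space and $(4,12,3,3)$ on its boundary. Together with \eqref{eq:soft} this gives
\[
4\iint|A||\Phi|\Big(|\nabla\Phi|+\frac{|\Phi|}\rho\Big)+\int V|\Phi|^2\,dx\leq C(\epsilon^{1/2}+\epsilon^{1/4})\G[\Phi].
\]
We fix $\epsilon$ so that this is at most $\frac18\G[\Phi]$.

In the half-ball we have $e\leq2\nu\rho^{\nu-2}$ and $\rho^\nu\leq\chi_0^2\leq2\rho^\nu$. If $\rho_*^\nu\leq1/2$, then $|\Psi|\leq2|\Phi|$ for $\rho<\rho_*$, and \eqref{eq:soft} with $\sigma=\nu/2$ implies
\[
\iint_{\rho<\rho_*}e\,|\Psi|^2+\kappa_c\int_{|x|<\rho_*}\frac{|\chi_0\psi|^2}{|x|}\,dx\leq C\rho_*^{\nu/2}\G[\Phi].
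\]
We fix $\rho_*>0$ so that this, too, is at most $\frac18\G[\Phi]$. The rest of the error term is bounded by Hardy's inequality in $t$, applied to $\chi_0\Psi$ minus its boundary value:
\begin{align*}
\iint_{\rho_*<\rho<1}e\,|\Psi|^2&\leq\iint_{\rho_*<\rho<1}\frac{|\chi_0\Psi|^2}{16\rho^2}\\
&\leq\frac12\iint_{|x|<1}|\partial_t(\chi_0\Psi)|^2+\frac1{8\rho_*^2}\int_{|x|<1}|\chi_0\psi|^2\,dx .
\end{align*}

\emph{Step 4. Away from the nuclei.} We undo the scaling and insert these estimates into \eqref{eq:ims}. The result is
\[
\Big(\psi,\Big(D_A-\frac{\kappa_c}\delta-V\Big)\psi\Big)\geq\frac12\E[\chi_0\Psi]-\int U|\chi_0\psi|^2\,dx,
\]
where $U:=V+C/\max\{|x-R_j|,\ell_j\}$ in the cell of $R_j$. Expanding $\iint|(\partial_t+|D_A|)\chi_0\Psi|^2\geq0$ shows that $\E[\chi_0\Psi]\geq(\chi_0\psi,|D_A|\chi_0\psi)$. We now sum over an electron system and apply \eqref{eq:half}, \eqref{eq:bks} and \eqref{eq:lt12}. The sum is bounded from below by
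\begin{align*}
-\tfrac14\tr(|D_A|-2U)_-&\geq-\tfrac14\tr\big((p+A)^2-|B|-4U^2\big)_-^{1/2}\\
&\geq-C\Big(\sum_j\frac1{\ell_j}+\int\big(V^4+|B|^2\big)\,dx\Big).
\end{align*}
By \eqref{eq:radii}, Theorem \ref{main} follows. \qed

\subsection{Proof of Theorem \ref{explicit}}

Here we use the cut-off functions with $\nu=2$ and $\ell_j=d_j$. The two inequalities correspond to the parameters
\[
(\kappa,\lambda,z)=(\kappa_c,\,1,\,1.03)\qquad\text{and}\qquad(\kappa,\lambda,z)=\big(\tfrac{112}{137},\,\tfrac{39}{40},\,0.96\big),
\]
respectively. In the cell of $R_j$ let $U:=\min\{6/d_j,\,z/|x-R_j|\}$. Let $w_0:=4/d_j^2$ on $\{\rho_j<d_j\}$ and $w_0:=0$ elsewhere. With $\nabla_A:=(\nabla_x+iA,\partial_t)$ we set
\[
\mathcal O[\Phi]:=\iint\big(|\nabla_A\Phi|^2-w_0|\Phi|^2\big)-\int U|\Phi|^2\,dx .
\]

\emph{Step 1. The outer form.} Let $\Phi_n(\cdot,t)=T_t\psi_n$, where the $T_t$ are contractions commuting with $J$, and assume that $\nabla_A\Phi_n\in L_2$. We claim that
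\begin{equation}\label{eq:outer}
\sum_n\mathcal O[\Phi_n]\geq-c(z)\sum_j\frac1{d_j},\qquad c(1.03)<12.3,\quad c(0.96)<11.
\end{equation}
Put $t_0=3/(2U)$. Expanding $\int_0^\infty|u'+\frac32(t+t_0)^{-1}u|^2dt\geq0$ gives
\[
U|u(0)|^2\leq\int_0^\infty\big(|u'|^2+w_1|u|^2\big)\,dt,\qquad w_1:=\frac{15}{4(t+t_0)^2}.
\]
Hence $\mathcal O[\Phi]\geq\iint(|(p+A)\Phi|^2-(w_0+w_1)|\Phi|^2)$. We apply \eqref{eq:half} and \eqref{eq:lt1} at each height $t$ and find
\[
\sum_n\mathcal O[\Phi_n]\geq-\frac{2\cdot1.456}{15\pi^2}\iint(w_0+w_1)^{5/2}.
\]
Now $\int_0^\infty w_1^{5/2}dt=\frac4{81}(\frac{15}4)^{5/2}U^4<1.345\,U^4$. The integral of $U^4$ over the $j$-th cell is at most $32\pi z^3/d_j$, and the unit half-ball has volume $\pi^2/4$. By Minkowski's inequality in each cell we may take
\[
c(z)=\frac{2\cdot1.456}{15\pi^2}\Big[4\big(\pi^2/4\big)^{2/5}+\big(1.345\cdot32\pi z^3\big)^{2/5}\Big]^{5/2}.
\]
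The bracket is less than $13.12$ for $z=1.03$ and less than $12.52$ for $z=0.96$. This proves \eqref{eq:outer}.

\emph{Step 2. The potential.} We claim that on $\R^3$
\begin{equation}\label{eq:pot}
W_\kappa\leq\sum_{j\geq1}\Big(\frac\kappa{|x-R_j|}+\frac{0.1}{d_j}\Big)\chi_j^2+\lambda U\chi_0^2 .
\end{equation}
In the cell of $R_j$, in units where $d_j=1$, we have to show that
\[
W_\kappa-\kappa/r+(\kappa/r-\lambda U)\chi_0^2\leq0.1\chi_j^2 .
\]
For $r<z/6$ we have $\chi_0^2\leq2r^2$ and $\chi_j^2>0.94$, and the left side is at most $0.02+\kappa^2/(12\lambda)<0.09$. For $z/6\leq r\leq0.9$ the inequality holds because $\lambda z-\kappa>0.1$. For $r>0.9$ we have $\chi_0^2\geq0.9639$, so it suffices that $f_\kappa\leq0.9639(\lambda z-\kappa)$. In the first case $f_\kappa<0.1187$ and $\lambda z-\kappa>0.1239$. In the second, $f_\kappa<0.113$ and $\lambda z-\kappa>0.1184$. This proves \eqref{eq:pot}.

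\emph{Step 3. Proof of \eqref{eq:expla}.} For $\nu=2$, formula \eqref{eq:e} reads $e=4/(1+\chi)+4\mu\chi$. Since $\mu<1/2$, we have $e\leq4=4\chi^2+4\chi_0^2$. We use \eqref{eq:inner} with $A=0$ and $\eta=0.03$, so that $4\mu^2/\eta-1<24$. By \eqref{eq:hard}, in the scaled variables,
\[
I_j\geq0.1\int|\chi\psi|^2\,dx-4\iint_{\rho<1}|\chi_0\Psi|^2-24m^2\iint|\chi\Psi|^2 .
\]
Since $|D_0|\geq m$, we have $m^2\iint|\Psi|^2\leq\frac m2\|\psi\|^2$. Thus \eqref{eq:ims} and \eqref{eq:pot} give
\[
\big(\psi,(D_0+12m-W_{\kappa_c})\psi\big)\geq\mathcal O[\chi_0\Psi].
\]
Inequality \eqref{eq:expla} now follows from \eqref{eq:outer}.

\emph{Step 4. Removing the spin term.} For \eqref{eq:explb} we modify the extension. Let
\[
Y:=\Big(\tfrac2{41}(p+A)^2+\Sigma\cdot B\Big)_-^{1/2},\qquad S:=\big(D_A^2+\vartheta Y^2\big)^{1/2},\qquad\vartheta:=\tfrac{41}{321}.
\]
These operators commute with $J$, and $D_A^2+Y^2\geq\frac{39}{41}(p+A)^2$. By \eqref{eq:bks} and \eqref{eq:lt12},
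\begin{equation}\label{eq:cost}
\begin{split}
4\tr(S-|D_A|)\leq4\sqrt\vartheta\,\tr Y&\leq4\sqrt\vartheta\,\Big(\frac{41}2\Big)^{3/2}\frac1{8\pi}\int|B|^2\,dx\\
&\leq\frac{133}{8\pi}\int|B|^2\,dx .
\end{split}
\end{equation}
For $\psi\in\HH_A\cap H^{1/2}$ we now put $\Psi(\cdot,t):=e^{-tS}\psi$. Then
\begin{gather*}
\iint|\partial_t\Psi|^2=\iint\big(|D_A\Psi|^2+\vartheta|Y\Psi|^2\big)=\tfrac12(\psi,S\psi),\\
2\re\iint\langle\partial_t\Psi,D_A\Psi\rangle=-(\psi,D_A\psi).
\end{gather*}
Consequently,
\[
\Delta[\psi]:=\big(\psi,(S-|D_A|)\psi\big)=\iint\big(|(\partial_t+D_A)\Psi|^2+\vartheta|Y\Psi|^2\big).
\]
Since $(\frac{41}{40}+7)\vartheta=\frac{41}{40}$, we obtain
\begin{align*}
&(\psi,D_A\psi)+8\Delta[\psi]=(\psi,S\psi)+7\Delta[\psi]\\
&\qquad=\iint\Big(\tfrac{39}{40}|\partial_t\Psi|^2+\tfrac{41}{40}\big(|D_A\Psi|^2+|Y\Psi|^2\big)+7|(\partial_t+D_A)\Psi|^2\Big).
\end{align*}
Put $\D_A:=\partial_t+\ba\cdot(p+A)$. We use $7|u+v|^2\geq\frac{13}2|u|^2-91|v|^2$ with $v=m\beta\Psi$, and $m^2\iint|\Psi|^2\leq\frac m2\|\psi\|^2$. This leads to
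\begin{equation}\label{eq:nospin}
\big(\psi,(D_A+46m)\psi\big)+8\Delta[\psi]\geq\iint q,\qquad q:=\lambda|\nabla_A\Psi|^2+\tfrac{13}2|\D_A\Psi|^2 .
\end{equation}

\emph{Step 5. Proof of \eqref{eq:explb}.} Let $\varphi:=|\Psi|$ and $\lambda':=\lambda+\frac{13}{42}$. We claim that $q\geq\lambda'|\nabla\varphi|^2$ almost everywhere. At a given point, choose an orthonormal frame of $\R^4$ whose first vector is parallel to $\nabla\varphi$. Let $\xi_0,\ldots,\xi_3$ be the covariant derivatives of $\Psi$ along this frame. For a unit vector $(n,n_t)$ the matrix $n_t-i\ba\cdot n$ is unitary, so $\D_A\Psi$ is a sum of unitary matrices applied to the $\xi_k$. Hence
\[
|\nabla\varphi|\leq|\xi_0|\leq|\xi_1|+|\xi_2|+|\xi_3|+|\D_A\Psi| .
\]
The claim follows from the Schwarz inequality, since $3/\lambda+2/13=42/13$.

Therefore $q\geq\lambda\chi_0^2|\nabla_A\Psi|^2+\lambda'\sum_{j\geq1}\chi_j^2|\nabla\varphi|^2$. The functions $\chi_j^2$ have Lipschitz gradients, and their normal derivatives vanish at $t=0$. An integration by parts gives
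\[
\iint q\geq\lambda\iint|\nabla_A(\chi_0\Psi)|^2+\sum_{j\geq1}\iint_{\rho_j<d_j}\Big(\lambda'|\nabla(\chi_j\varphi)|^2-\frac{e_j}{d_j^2}\varphi^2\Big),
\]
where
\[
e_j:=\frac{4\lambda}{1+\chi_j}+8(\lambda'-\lambda)\chi_j\leq4\lambda\chi_0^2+4\lambda'\chi_j^2 .
\]
The last inequality amounts to $(\lambda'-\lambda)(2-\chi_j)(1+\chi_j)\leq\lambda$, which holds since $\frac{13}{42}\cdot\frac94<\frac{39}{40}$. We apply \eqref{eq:hard}, with $\G_0$, to $\chi_j\varphi$ and note that $\frac2\pi\lambda'>0.8177>\kappa$. Together with \eqref{eq:pot} and \eqref{eq:nospin} this yields
\[
\big(\psi,(D_A+46m-W_\kappa)\psi\big)\geq\lambda\,\mathcal O[\chi_0\Psi]-8\Delta[\psi].
\]
By \eqref{eq:half}, $8\sum_n\Delta[\psi_n]\leq4\tr(S-|D_A|)$. Thus \eqref{eq:explb} follows from \eqref{eq:outer} and \eqref{eq:cost}. \qed

\section{The forms on a finite interval}\label{sec:interval}

\subsection{The angular problem}

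Separation of variables will reduce Proposition \ref{key} to a family of forms on the interval $(0,\pi/2)$. In this subsection, integrals and norms refer to this interval. Let $v=(a,b)$ be a pair of real functions in $C^1[0,\pi/2]$ with $v(0)=0$. For integers $k\geq1$ we put
\begin{align*}
T_k[v]&:=\int\Big(a'^2+b'^2+\frac{k(k-1)a^2+k(k+1)b^2}{\sin^2\theta}\Big)\,d\theta,\\
L_k[v]&:=\int\big(k(a^2-b^2)+a'b-ab'-2kab\cot\theta\big)\,d\theta,\\
Q_k[v]&:=T_k[v]+2\mu L_k[v]-\kappa_c|v(\tfrac\pi2)|^2 .
\end{align*}

\begin{lemma}\label{angular}
For all $k\geq1$,
\[
Q_k[v]\geq0,\qquad|v(\tfrac\pi2)|^2\leq Q_k[v]+4\|v\|^2,\qquad T_k[v]\leq2Q_k[v]+C\|v\|^2 .
\]
\end{lemma}

\begin{proof}
Completing squares, we have
\[
T_k[v]+2\mu L_k[v]=\int\big((a'+\mu b)^2+(b'-\mu a)^2+P_k\big)\,d\theta
\]
with
\[
P_k=\Big(\frac{k(k-1)}{\sin^2\theta}+2\mu k-\mu^2\Big)a^2-4\mu kab\cot\theta+\Big(\frac{k(k+1)}{\sin^2\theta}-2\mu k-\mu^2\Big)b^2 .
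\]
We absorb the mixed term into $k(k+1)b^2\cot^2\theta$ and find
\[
P_k\geq\Big(k(k-1)+2\mu k-\mu^2-\frac{4\mu^2k}{k+1}\Big)a^2+\big(k(k+1)-2\mu k-\mu^2\big)b^2 .
\]
Thus $P_1\geq0$, and $P_k\geq|v|^2$ for $k\geq2$. Also, $(a'+\mu b)^2+(b'-\mu a)^2\geq(|v|')^2$, and for every $s>0$
\[
s|v(\tfrac\pi2)|^2=2s\int|v||v|'\,d\theta\leq\int\big((|v|')^2+s^2|v|^2\big)\,d\theta .
\]
Since $\kappa_c<1$, the choice $s=2$ proves the second assertion. The choice $s=1$ proves the first one for $k\geq2$. The third assertion follows from the bound $|L_k[v]|+|v(\frac\pi2)|^2\leq C\|v\|(T_k[v]^{1/2}+\|v\|)$.

It remains to show that $Q_1\geq0$, and this is where the value of $\mu$ matters. Put $f=a'-a\cot\theta$ and $g=b'+b\cot\theta$. Integration by parts gives
\begin{equation}\label{eq:green}
\int(fb+ag)\,d\theta=a(\tfrac\pi2)b(\tfrac\pi2)
\end{equation}
and
\[
Q_1[v]=\int\big(f^2+g^2+a^2+b^2+2\mu(a^2-b^2+fb-ag)\big)\,d\theta-\kappa_c|v(\tfrac\pi2)|^2 .
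\]
Consider $v_0=(a_0,b_0)=(\theta,\,1-\theta\cot\theta)$. It satisfies $f_0=b_0$, $g_0=a_0$ and $v_0(\frac\pi2)=(\frac\pi2,1)$. We apply \eqref{eq:green} to the pairs $(a,b_0)$ and $(a_0,b)$ and obtain for the bilinear form
\[
Q_1[v_0,v]=\Big(1+\mu-\frac\pi2\kappa_c\Big)a(\tfrac\pi2)+\Big(\frac\pi2(1-\mu)-\kappa_c\Big)b(\tfrac\pi2).
\]
Both coefficients vanish, by the definitions of $\mu$ and $\kappa_c$.

Subtracting a multiple of $v_0$, we may therefore assume that $a(\frac\pi2)=0$. Then $\int ag=-\int fb$ by \eqref{eq:green}. Since $f^2+4\mu fb\geq-4\mu^2b^2$, we get
\[
Q_1[v]\geq\|g\|^2-(4\mu^2+2\mu-1)\|b\|^2-\kappa_c\,b(\tfrac\pi2)^2 .
\]
From $(b\sin\theta)'=g\sin\theta$ and the Schwarz inequality,
\[
b(\theta)^2\leq\frac{\|g\|^2}{\sin^2\theta}\int_0^\theta\sin^2s\,ds .
\]
Hence $b(\frac\pi2)^2\leq\frac\pi4\|g\|^2$ and $\|b\|^2\leq\frac12\|g\|^2$. As $\frac\pi4\kappa_c=\frac12(1+\mu)$ and $\mu<0.424$, we conclude that
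\[
Q_1[v]\geq\big(1-2\mu^2-\tfrac32\mu\big)\|g\|^2\geq0 .\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{key}}

By density we may assume that $\Phi$ is smooth and compactly supported in $\overline{\R^4_+}\setminus\{0\}$. In the chiral representation $\ba=\bs\oplus(-\bs)$, and the reflection $x\mapsto-x$ carries one block into the other. It is thus enough to treat $\C^2$-valued functions with $\ba=\bs$.

Write $x=r\omega$ with $|\omega|=1$, and $\sigma_r=\bs\cdot\omega$, $L=x\times p$. The space $L_2(\mathbb S^2,\C^2)$ has an orthonormal basis of pairs $\Omega$, $i\sigma_r\Omega$. These are spherical harmonics of degrees $k-1$ and $k$, with $k\geq1$, on which $\bs\cdot L$ equals $k-1$ and $-k-1$, respectively. We have $\bs\cdot p=-i\sigma_r(\partial_r-r^{-1}\bs\cdot L)$, and all our forms split into sums over these pairs. Hence we may assume that
\[
\Phi=r^{-1}\big(a(r,t)+b(r,t)\,i\sigma_r\big)\Omega .
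\]
Then
\[
r\D\Phi=\Big(\partial_ta+\partial_rb+\frac krb\Big)\Omega+\Big(\partial_tb-\partial_ra+\frac kra\Big)i\sigma_r\Omega .
\]
We introduce the coordinates $r=e^\tau\sin\theta$, $t=e^\tau\cos\theta$, in which $\Gamma=\cos\theta+i\sigma_r\sin\theta$. With a prime denoting $\partial_\theta$,
\[
r\rho\,\Gamma\D\Phi=(\partial_\tau a+b'+kb\cot\theta-ka)\,\Omega+(\partial_\tau b-a'+ka\cot\theta+kb)\,i\sigma_r\Omega .
\]
The coefficients are real, so we may take $v=(a,b)$ real. The terms $a\partial_\tau a+b\partial_\tau b$ integrate to zero, and we find
\begin{align*}
\G[\Phi]&=\Rad[\Phi]+\int_\R Q_k[v]\,d\tau,&\Rad[\Phi]&=\int_\R\|\partial_\tau v\|^2\,d\tau,\\
\iint h\frac{|\Phi|^2}{\rho^2}&=\int_\R h\|v\|^2\,d\tau,&\int h\frac{|\Phi|^2}{|x|}\,dx&=\int_\R h|v(\tfrac\pi2)|^2\,d\tau,
\end{align*}
as well as $\iint h|\nabla\Phi|^2=\int_\R h(\|\partial_\tau v\|^2+T_k[v])\,d\tau$. Here $h=h(e^\tau)$. Since $Q_k\geq hQ_k$, both \eqref{eq:key1} and \eqref{eq:key2} follow from Lemma \ref{angular}.

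For $\G_0$ we expand in scalar spherical harmonics. The resulting angular forms are bounded from below by $Q[a]=\|a'\|^2-\frac2\pi a(\frac\pi2)^2$, where $a(0)=0$. This is non-negative by the Schwarz inequality, and $a(\frac\pi2)^2\leq Q[a]+4\|a\|^2$ as before. \qed

\section{Stability of matter}

To pass from the one-body bounds to the Hamiltonian $H$ we use the electrostatic inequality of Lieb and Yau \cite{LiYa}, see also \cite[Chapter 5]{LiSe}. If $M\geq2$ and all nuclear charges equal $Z$, then for any $0<s<1$
\begin{equation}\label{eq:ly}
V_c\geq-\sum_{i=1}^N\Big(\frac Z{\delta(x_i)}+F(x_i)\Big)+\frac{Z^2}8\sum_j\frac1{d_j}.
\end{equation}
Here, in the cell of $R_j$ and with $r=|x-R_j|$,
\[
F(x)=\begin{cases}\dfrac1{2d_j(1-r^2/d_j^2)},&r\leq sd_j,\\[3mm]\big(\sqrt{2Z}+\frac12\big)/r,&r>sd_j.\end{cases}
\]
We take $s=0.9$.

\begin{proof}[Proof of Theorem \ref{stability}]
Let $\kappa=\kappa_c$ in (i) and (ii), and $\kappa=112/137$ in (iii). The energy of a fixed state is affine in each $Z_j\in[0,\kappa/\alpha]$. We may therefore assume that each charge is either $0$ or $\kappa/\alpha$, and discard the nuclei of charge $0$. If none remains, then $H\geq0$.

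The one-particle density matrix of a normalized state in $\bigwedge^N\HH_A$ has trace $N$, eigenvalues in $[0,1]$ and range in $\HH_A$. The inequalities of Theorems \ref{main} and \ref{explicit} remain valid when the terms on their left sides are weighted with these eigenvalues. Indeed, one may apply them to any finite collection of the negative terms.

If one nucleus remains, we drop the electron repulsion and let $d_1\to\infty$ in these theorems. Otherwise we use \eqref{eq:ly}, which contributes the term $\frac{\kappa^2}{8\alpha}\sum_jd_j^{-1}$ to $H$.

For $\alpha\leq1$ we have $\int(\alpha F)^4dx\leq C\sum_jd_j^{-1}$. Theorem \ref{main} with $V=\alpha F$ then gives
\[
H\geq\Big(\frac{\kappa_c^2}{8\alpha}-C\Big)\sum_j\frac1{d_j}+\Big(\frac1{8\pi\alpha}-C\Big)\int|B|^2\,dx .
\]
This is non-negative for small $\alpha$, which proves (i).

For $\alpha\leq1/137$ we have $\kappa/\delta+\alpha F\leq W_\kappa$. Part (ii) follows from \eqref{eq:expla}, since $137\kappa_c^2/8>14>12.3$. Part (iii) follows from \eqref{eq:explb}, since $112^2/(8\cdot137)>11$ and $1/\alpha>133$.
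\end{proof}

\end{document}
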